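\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\CAlg}{\mathbf{CAlg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lla}{\longleftarrow}

\begin{document}
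\title{Rational $G$-equivariant homotopy types for all compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary compact Lie group $G$ we build an abelian category
$\cU(G)$ from the Weyl groups of flags of subgroups. We prove that the
homotopy theory of nilpotent rational $G$-spaces of finite type is
opposite to that of commutative differential graded algebras in
$\cU(G)$ satisfying Sullivan's finiteness condition. Fixed point sets
may be empty or disconnected. Such models were previously available for
finite and for abelian groups. We deduce that the rational
$G$-homotopy type of a compact Hamiltonian K\"ahler $G$-manifold is a
formal consequence of cohomology, and we determine which simply
connected models come from finite $G$-complexes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}
Rational equivariant homotopy theory is expected to be algebraic for
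every compact Lie group $G$. The stable form of this expectation is
Greenlees's conjecture \cite{Gconj} that rational $G$-spectra are the
differential graded objects of an abelian category. It is proved for
tori in \cite{GStorus}, and for $SU(3)$ and its subgroups in
\cite{Gsu3}, by working through the subgroups one block at a time.

The unstable form is older. It asks for an extension to $G$-spaces,
taking account of all fixed point sets, of Sullivan's equivalence
\cite{Sullivan,BG} between rational spaces and commutative differential
graded algebras (CDGAs). This was given for finite groups by
Triantafillou \cite{Tri} in 1982, and for the circle and other abelian
groups by Scull \cite{Scull} and Mandell--Scull \cite{MS} in 2002.
We know of no such model for a non-abelian group of positive dimension,
unless the isotropy is severely restricted.

Here we solve the unstable problem for all compact Lie groups at once.
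We define a graded abelian category $\cU(G)$ with a tensor product, and
prove (Theorem \ref{thm:main}) that there is an equivalence of
$\infty$-categories
$$\{\mbox{admissible rational $G$-spaces}\}^{\op}\simeq
\{\mbox{admissible CDGAs in $\cU(G)$}\}[\mbox{quasi-isomorphisms}^{-1}].$$
The word `admissible' refers to Sullivan's conditions of nilpotence and
finite type, imposed at each subgroup. The fixed point sets need not be
connected or non-empty, there may be infinitely many orbit types, and
no classification of subgroups is used.

\subsection{The shape of the model}
The data at a subgroup $H$ is of the same kind as in the stable models.
The Weyl group $W(H)=N_G(H)/H$ has identity component $W^e(H)$ and
component group $W^d(H)$, and $R(H)=H^*(BW^e(H))$ is a polynomial ring.
An object $M$ of $\cU(G)$ has a stalk $M(H)$, which is a module over the
twisted group ring $R(H)[W^d(H)]$.

A pair $H\supset K$ also has a Weyl group, $(N_G(H)\cap N_G(K))/K$, and
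hence a polynomial ring $R(H,K)$. The stalks are linked by $R(K)$-linear
maps
\begin{equation}\label{eq:delta}
\delta_{HK}: M(K)\lra R(H,K)\otimes_{R(H)}M(H),
\end{equation}
which respect conjugation and satisfy one associativity condition for
each triple. In the model of a $G$-space $X$, the stalk at $H$ has
cohomology $H^*_{W^e(H)}(X^H)$, and $\delta_{HK}$ represents the
inclusion $X^H\subseteq X^K$.

\subsection{Strategy}
A $G$-space is a diagram of spaces on the orbit category. When $G$ is
finite one may apply polynomial forms to each term and obtain an
algebraic object. In general the orbit category has a topology, and the
problem is to remove it. There are three steps.

First we replace subgroups by flags of subgroups. In the category of
flags every non-empty morphism space is a torsor for a Weyl group.
The Borel construction therefore turns a $G$-space into a diagram on a
\emph{discrete} category, lying over a diagram of classifying spaces,
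and no information is lost.

Second, we show that this whole diagram of classifying spaces is formal.
For non-abelian groups there is no natural choice of polynomial
generators to work with. Instead we use Chern--Weil theory, which is
natural, and then descend from $\C$ to $\Q$. Descent is possible for
arbitrary diagrams because formality amounts to the existence of a
certain derivation, and that is a linear condition.

At this point we have diagrams of algebras whose \emph{cohomology} lies
in $\cU(G)$. The third step is a cobar construction which replaces them
by algebras in $\cU(G)$ itself.

\subsection{Consequences}
We give two applications. Theorem \ref{thm:kahler} states that the model
of a compact Hamiltonian K\"ahler $G$-manifold is its cohomology, with
zero differential. This includes all smooth projective varieties with a
linear action. It is the equivariant form of the theorem of Deligne,
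Griffiths, Morgan and Sullivan \cite{DGMS}. Theorem \ref{thm:finite}
gives a necessary and sufficient condition for a simply connected model
to be realized by a finite $G$-complex.

We do not construct minimal models, and we make no claim about the
stable conjecture.

\subsection{Associated work}
The closest precursor is \cite{MS}, where Borel constructions indexed on
pairs of subgroups of an abelian group are used to reach a discrete
category. For tori, Zoller \cite{Zoller} gives finite models for spaces
with finitely many orbit types and characterizes those of finite
complexes. Recent treatments of discrete groups and finite diagrams are
\cite{MFS,Golub}. Formality of K\"ahler $G$-manifolds was studied for
finite groups in \cite{FT} and for tori in \cite{ScullK}, and formality
of a single Borel construction in \cite{Lillywhite,Teleman}.

Several ideas are borrowed. The language of flags, extended modules and
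component groups comes from Greenlees's stable models
\cite{Gflags,Gtoral}. Subdivision of categories whose endomorphisms are
invertible is familiar from \cite{Slominska} and from stratified
homotopy theory \cite{Haine}. The Koszul duality of Lemma
\ref{lem:koszul} is standard, and underlies \cite{GSfree}. Our use of
connections is close to that of Freed and Hopkins \cite{FH}. The
relation between formality and the grading goes back to
\cite{Sullivan}; see \cite{MR,Emprin} for its infinitesimal form and for
descent, and \cite{CH} for the passage from purity to formality.

\subsection{Organization}
Section \ref{sec:abelian} defines the abelian category. The three steps
of the strategy occupy Sections \ref{sec:flags}, \ref{sec:formal} and
\ref{sec:models}, and the last of these ends with the main theorem.
K\"ahler manifolds are treated in Section \ref{sec:kahler}. Section
\ref{sec:finite} deals with finite complexes and closes with a
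calculation for $SU(3)$.

\subsection{Notation}
Throughout, $G$ is a compact Lie group, subgroups are closed, and
$\supset$ denotes strict containment. Cohomology is rational unless
otherwise stated, and $H^*_W$ is Borel cohomology. We write $\cS$ for the
$\infty$-category of spaces \cite{HTT} and $\CAlg$ for that of unbounded
rational CDGAs \cite[7.1.4]{HA}. The cochains $C^*(S)\in\CAlg$ on a space
are represented by polynomial forms.

It costs nothing to restrict the isotropy. We fix a set $\cV$ of
subgroups closed under conjugation, the main case being the set of all
subgroups. A \emph{$G$-space} is a $G$-CW complex with isotropy in $\cV$.
If $\cO$ is the topological category of orbits $G/H$ with $H\in\cV$,
then taking fixed points identifies the $\infty$-category of $G$-spaces
with $\Fun(\cO^{\op},\cS)$ \cite{Elmendorf,DKsing}.

A space is \emph{admissible} if it has finitely many components
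(possibly none), each nilpotent with finite dimensional rational
homology in every degree. A CDGA is \emph{admissible} if it is
quasi-isomorphic to a finite product (possibly empty) of minimal
Sullivan algebras with finitely many generators in each degree. A
$G$-space $X$ is \emph{admissible}, or \emph{rational}, if $X^H$ is so
for all $H\in\cV$. An admissible $G$-space has a rationalization
$X\lra X_{\Q}$, obtained by rationalizing its diagram of fixed points.

\section{The abelian category}
\label{sec:abelian}
The model depends on one fact about compact Lie groups, which says that
centralizers account for all small movements of a fixed point in an
orbit. We draw out its consequences and then make the definition.

\subsection{Weyl groups of flags}
A \emph{flag} is a non-empty finite chain
$F=(H_0\supset\cdots\supset H_n)$ in $\cV$. Its top is $t(F)=H_0$ and its
bottom is $b(F)=H_n$. We treat flags as sets of subgroups, and write $H$
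for the flag $(H)$. Put
$$N(F)=\bigcap_i N_G(H_i),\qquad W(F)=N(F)/b(F),\qquad
R(F)=H^*(BW^e(F)).$$
Here $W^e(F)$ is the identity component of $W(F)$. We write $\fw(F)$ for
its Lie algebra, $N^e(F)$ for its inverse image in $N(F)$, and $W^d(F)$
for the finite group $N(F)/N^e(F)$. The ring $R(F)$ is polynomial on
finitely many generators of positive even degree.

If $E\subseteq F$ then $N^e(F)\subseteq N^e(E)$, and the homomorphism
$W(F)\lra W(E)$ gives a ring map $R(E)\lra R(F)$. Conjugation by $g\in G$
gives an isomorphism $R(F)\cong R({}^gF)$, which is the identity if
$g\in N^e(F)$.

\begin{lemma}\label{lem:open}
Let $F$ be a flag with top $K$.

(a) For every subgroup $H$, the orbits of $N(F)$ on $(G/H)^K$ are open.

(b) The homomorphism $W^e(F)\lra W^e(K)$ is surjective.
\end{lemma}

\begin{proof}
At a point $x$ with isotropy algebra $\mathfrak{g}_x$, the tangent space
of $(G/H)^K$ is $(\mathfrak{g}/\mathfrak{g}_x)^K$. Since $K$ is compact
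this is a quotient of $\mathfrak{g}^K$, the Lie algebra of the
centralizer of $K$. The centralizer lies in $N(F)$, which proves (a).
Part (b) is the case $H=K$.
\end{proof}

By (a) and compactness, there are only finitely many ways, up to
conjugacy, of adding a conjugate of $H$ to the top of $F$. Hence if
$\cV/G$ is finite there are finitely many conjugacy classes of flags.

\begin{lemma}\label{lem:segal}
Suppose $F=F^+\cup F^-$ with $b(F^+)=K=t(F^-)$. Then $R(F)$ is a free
$R(F^+)$-module with finitely many generators in each degree, and the
natural map
$$R(F^+)\otimes_{R(K)}R(F^-)\lra R(F)$$
is an isomorphism.
\end{lemma}

\begin{proof}
Since $N(F)=N(F^+)\cap N(F^-)$ and $K\subseteq N(F^+)$, the group $W(F)$
is the inverse image of the subgroup $W(F^+)$ under $W(F^-)\lra W(K)$.
By Lemma \ref{lem:open}(b), both
$$W^e(F^-)\lra W^e(K)\quad\mbox{and}\quad W^e(F)\lra W^e(F^+)$$
are surjective, and their kernels have the same identity component $L$.
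A finite covering of connected groups induces a rational equivalence of
classifying spaces. Rationally we therefore have two fibrations with
fibre $BL$, whose spectral sequences are concentrated in even degrees.
Choose elements of $R(F^-)$ restricting to a basis of $H^*(BL)$. By the
Leray--Hirsch theorem they form a basis of $R(F^-)$ over $R(K)$, and
their images form a basis of $R(F)$ over $R(F^+)$.
\end{proof}

\begin{cor}\label{cor:limits}
If $t(E)=K$, the functor $R(E)\otimes_{R(K)}(-)$ is exact, and it
preserves all limits of non-negatively graded modules.
\end{cor}

\begin{proof}
Take $F^+=K$ and $F^-=E$. Each degree of $R(E)\otimes_{R(K)}M$ is then
naturally a finite sum of homogeneous components of $M$.
\end{proof}

\subsection{Extended modules}
\begin{defn}\label{def:U}
An \emph{$R$-module} $M$ consists of a non-negatively graded
$R(F)$-module $M(F)$ for each flag $F$, together with maps
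$$M(E)\lra M(F)\quad (E\subseteq F),\qquad
g: M(F)\lra M({}^gF)\quad (g\in G)$$
linear over the corresponding ring maps. The first kind must be
transitive, the second must form an action of $G$ commuting with the
first, and $N^e(F)$ must act trivially on $M(F)$.

The module is \emph{extended} if
$R(F)\otimes_{R(t(F))}M(t(F))\lra M(F)$ is an isomorphism for every $F$.
We write $\cU=\cU(G|\cV)$ for the category of extended modules, and
$\cU(G)$ when $\cV$ consists of all subgroups.
\end{defn}

No topology is involved here, since $G$ acts as an abstract group. By
Corollary \ref{cor:limits}, $\cU$ is abelian and is closed under all
limits of $R$-modules. It is also closed under the flagwise tensor
product over $R$.

An extended module is determined by its stalks $M(H)$, their conjugation
maps, and the maps (\ref{eq:delta}). Transitivity amounts to the
condition that for each $H\supset K\supset L$ the two maps
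\begin{equation}\label{eq:assoc}
M(L)\lra R(K,L)\otimes_{R(K)}R(H,K)\otimes_{R(H)}M(H)
=R(H,K,L)\otimes_{R(H)}M(H)
\end{equation}
given by $(1\otimes\delta_{HK})\delta_{KL}$ and by $\delta_{HL}$ agree.
This is the description in the introduction.

\begin{defn}
An \emph{$R$-algebra} is an $R$-module $A$ in which each $A(F)$ is a CDGA
over $R(F)$ and the structure maps are maps of CDGAs. The differential on
$R(F)$ is zero. A \emph{CDGA in $\cU$} is an $R$-algebra whose underlying
module is extended. It is \emph{admissible} if the Koszul complex
$\Q\otimes^{\mathbb{L}}_{R(H)}A(H)$ is admissible for every $H\in\cV$.
Quasi-isomorphisms are defined flagwise.
\end{defn}

\subsection{Small cases}
\label{subsec:small}
If $G$ is finite then all the rings are $\Q$, and a CDGA in $\cU(G)$ is a
functor from the orbit category to CDGAs, as in \cite{Tri}. If $G$ is
the circle it consists of a CDGA $A(G)$ and $\Q[c]$-algebras $A(C_n)$,
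with compatible maps $A(C_n)\lra A(C_{mn})\lra \Q[c]\otimes A(G)$;
compare \cite{Scull}.

For a non-abelian example take $G=SU(3)$, and let $\cV$ consist of $G$,
the trivial group and the conjugates of $H=SU(2)$. The normalizer of $H$
is $U(2)$, and there are seven conjugacy classes of flags.
$$\begin{array}{l|cc|}
F&W(F)&R(F)\\
\hline
(G)&1&\Q\\
(H),\ (G\supset H)&U(2)/SU(2)&\Q[x]\\
(1),\ (G\supset 1)&SU(3)&\Q[c_2,c_3]\\
(H\supset 1),\ (G\supset H\supset 1)&U(2)&\Q[x,y]\\
\hline
\end{array}$$
Here $x$ and $y$ are the Chern classes of $U(2)$, so that
$c_2\mapsto y-x^2$ and $c_3\mapsto -xy$. The last two rows show that,
unlike in the abelian case, $R(F)$ is not determined by the top and
bottom of $F$.

\section{Spaces over flags}
\label{sec:flags}
In this section we move from $G$-spaces to diagrams of cochain algebras
on a discrete category.

\subsection{Two categories of flags}
For flags $F$ and $E$ put
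$$\cF(F,E)=b(E)\backslash\{g\in G\mid E\subseteq {}^gF\},\qquad
\cD(F,E)=\pi_0\cF(F,E).$$
Multiplication in $G$ makes $\cF$ into a topological category. It is well
defined because ${}^hb(E)\subseteq b(D)$ whenever $D\subseteq{}^hE$. We
write $q:\cF\lra\cD$ for the functor to its homotopy category.

Distinct terms of a flag are never conjugate, so at most one subflag of
$F$ is conjugate to $E$. Hence $\cF(F,E)$ is either empty or a
$W(E)$-torsor. Each of its points $g$ gives a homomorphism
$c_g:W(F)\lra W(E)$ by conjugation. The conditions on the structure maps
in Definition \ref{def:U} say exactly that $M$ is a functor on
$\cD^{\op}$.

\begin{lemma}\label{lem:leftfib}
The functor $q$ is equivalent to a left fibration, with fibre $BW^e(F)$
over $F$.
\end{lemma}

\begin{proof}
Given a morphism $F\lra E$, the map $\cF(E,D)\lra\cF(F,D)$ either has
empty domain or is a map of $W(D)$-torsors, and hence a homeomorphism.
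The $\infty$-category $\cF_{F/}$ is therefore equivalent to the poset of
subflags of $F$ under reverse inclusion. The same holds for $\cD_{F/}$.
Thus $\cF_{F/}\lra\cD_{F/}$ is an equivalence for every $F$, which is the
condition for a left fibration. The fibre over $F$ is connected, with
loop space the kernel of $W(F)\lra W^d(F)$.
\end{proof}

It follows that left Kan extension $q_!$ of functors on $\cF$ is given at
$F$ by homotopy orbits for $W^e(F)$. Dually, right Kan extension $q_*$ of
functors on $\cF^{\op}$ is given by homotopy fixed points.

\subsection{From orbits to flags}
Define $\tau:\cF\lra\cO^{\op}$ by $\tau(F)=G/t(F)$. It takes $g:F\lra E$
to the $G$-map $G/t(E)\lra G/t(F)$ given by right multiplication by $g$.
Thus $(\tau^*X)(F)=X^{t(F)}$. Call a functor on $\cF$ or $\cF^{\op}$
\emph{local} if it inverts the morphism $F\lra t(F)$ represented by
$1\in G$, for every $F$.

\begin{prop}\label{prop:subdiv}
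The functor $\tau^*$ is an equivalence from $G$-spaces to local functors
$\cF\lra\cS$.
\end{prop}

\begin{proof}
Clearly $\tau^*$ takes values in local functors and detects equivalences.
Let $\tau_*$ be its right adjoint. By the triangle identity, it suffices
to show that the counit $\tau^*\tau_*Y\lra Y$ is an equivalence when $Y$
is local.

The space $(\tau_*Y)(G/H)$ is the limit of $Y(F)$ over the
$\infty$-category of pairs $(F,x)$ with $x\in(G/H)^{t(F)}$. After
conjugation, every such pair has the form $(F,1H)$ with
$t(F)\subseteq H$. The space of maps from $(F,1H)$ to $(E,1H)$ is the
homotopy fibre over $1H$ of
$$\cF(F,E)\lra (G/H)^{t(E)},\qquad g\longmapsto gH.$$
This map is $W(E)$-equivariant, so by Lemma \ref{lem:open}(a) it is a
fibre bundle over a union of components. Its homotopy fibre is therefore
its actual fibre, $b(E)\backslash\{g\in H\mid E\subseteq{}^gF\}$. This
identifies the indexing category with $\cF_H$, the category of flags for
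the group $H$ and the members of $\cV$ contained in it.

Let $\cF_H'\subseteq\cF_H$ be the full subcategory of flags with top $H$.
If $E$ has top $H$ then $\cF_H(E,F)=\cF_H(E,H\cup F)$. The inclusion of
$\cF'_H$ is thus a left adjoint, and the limit may be calculated over
$\cF'_H$. This category has the terminal object $H$, and $Y$ inverts the
maps to it. So the limit projects by an equivalence to $Y(F)$ for each
$F$ with top $H$. That projection is the counit at $F$.
\end{proof}

\subsection{Borel cochains}
For a $G$-space $X$, define
$$C_X=q_*C^*(\tau^*X)=C^*(q_!\tau^*X)\in\Fun(\cD^{\op},\CAlg).$$
Thus $C_X(F)$ is the algebra of cochains on the Borel construction of
$W^e(F)$ acting on $X^{t(F)}$. It is an algebra over $C_{\pt}=q_*\Q$, and
$H^*(C_{\pt})=R$. In this subsection tensor products are derived.

\begin{lemma}\label{lem:koszul}
Let $W$ be a compact connected Lie group and $C=C^*(BW)$. Let $\Gamma$ be
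the homotopy fixed point functor from local systems of rational complexes
on $BW$ to $C$-modules. Let $\Lambda$ be its left adjoint, so that
$\Lambda M$ has stalk $\Q\otimes_CM$.

(a) If $H^*(M)$ is bounded below and $\Q\otimes_CM\simeq0$ then
$M\simeq0$.

(b) The functors $\Gamma$ and $\Lambda$ are inverse equivalences between
the objects with no cohomology in negative degrees.
\end{lemma}

\begin{proof}
Write $H^*(C)=\Q[x_1,\ldots,x_r]$. The module $\Q$ is the iterated cone
$C/(x_1,\ldots,x_r)$, so it is built from finitely many free modules on
generators of non-negative degree. If $N/x_i\simeq0$ then an element of
positive degree acts invertibly on $H^*(N)$, and if this is bounded below
it vanishes. Applying this $r$ times gives (a).

Both functors preserve the absence of negative cohomology. Both sides of
the counit $\Q\otimes_C\Gamma L\lra L_b$ at the base point $b$ commute
with limits in $L$. Every local system is the limit of its cobar
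resolution by coinduced systems $b_*V$, and every complex $V$ is a
retract of a product of shifts of $\Q$. So we need only check the counit
for $L=b_*\Q$, where it is the Eilenberg--Moore equivalence
$\Q\otimes_C\Q\simeq C^*(W)$. The unit now becomes an equivalence after
applying $\Lambda$, and we apply (a) to its cone.
\end{proof}

\begin{prop}\label{prop:borel}
The functor $q_*$ is an equivalence from local functors
$\cF^{\op}\lra\CAlg$ with no negative cohomology to those
$C_{\pt}$-algebras $A$ in $\Fun(\cD^{\op},\CAlg)$ for which $H^*(A)$ lies
in $\cU$. The inverse is given by
$(\Lambda A)(F)=\Q\otimes_{C_{\pt}(F)}A(F)$.
\end{prop}

\begin{proof}
As a functor to $C_{\pt}$-algebras, $q_*$ has the left adjoint
$\Lambda A=\Q\otimes_{q^*q_*\Q}q^*A$. By Lemma \ref{lem:leftfib}, the
unit and counit at $F$ are those of Lemma \ref{lem:koszul} for
$W=W^e(F)$. Hence we have an equivalence on diagrams with no negative
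cohomology.

Let $K=t(F)$. The map $(\Lambda A)(K)\lra(\Lambda A)(F)$ is obtained by
applying $\Q\otimes_{C_{\pt}(F)}(-)$ to
$$C_{\pt}(F)\otimes_{C_{\pt}(K)}A(K)\lra A(F).$$
Since $R(F)$ is free over $R(K)$, the domain has cohomology
$R(F)\otimes_{R(K)}H^*(A(K))$. By Lemma \ref{lem:koszul}(a), $\Lambda A$
is local if and only if $H^*(A)$ is extended.
\end{proof}

\subsection{Disconnected spaces}
We need Sullivan's theorem for spaces with several components. Call a
CDGA \emph{split} if it has no negative cohomology and its $H^0$ is a
finite product of copies of $\Q$.

\begin{lemma}\label{lem:sullivan}
(a) The functor from the $\infty$-category of non-negatively graded CDGAs
to $\CAlg$ is an equivalence on split objects.

(b) The functor $C^*$ is a contravariant equivalence from admissible
rational spaces to admissible objects of $\CAlg$.
\end{lemma}

\begin{proof}
In either setting a split CDGA is equivalent to a finite product
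$\prod_iA_i$ of Sullivan algebras. If $B$ is a Sullivan algebra then in
either setting
\begin{equation}\label{eq:idem}
\Map(\textstyle\prod_iA_i,B)\simeq\coprod_i\Map(A_i,B).
\end{equation}
In $\CAlg$ this is because $A_i$ is the localization of the product at an
idempotent. In the non-negative model category of \cite{BG}, idempotent
cocycles lift uniquely along quasi-isomorphisms, so the product is
cofibrant, and (\ref{eq:idem}) holds for the simplicial sets
$\Hom(-,B\otimes A_{PL}(\Delta^\bullet))$. Finally $A_i$ is cofibrant in
both settings, so $\Map(A_i,B)$ is the same in both. This proves (a).

For connected spaces, (b) is the Sullivan--de Rham equivalence
\cite[Sections 9 and 10]{BG}. It holds for $\infty$-categories because it
comes from a Quillen adjunction. The general case follows from
(\ref{eq:idem}).
\end{proof}

\section{Formality}
\label{sec:formal}
Our next task is to replace $C_{\pt}$ by its cohomology $R$. This is
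trivial for one flag at a time, but we need it coherently for all flags
and all conjugations.

\subsection{Connections}
Let a compact connected Lie group $W$ act on a compact manifold $S$. The
Cartan complex is
$$\Omega_W(S)=\big(\Sym(\fw^*)\otimes\Omega^*(S;\C)\big)^W,\qquad
d_W=d-\textstyle\sum_au_a\,\iota(\xi_a),$$
where $\xi_a$ and $u_a$ are dual bases of $\fw$ and $\fw^*$, and $u_a$
has degree 2. A principal $W$-bundle $P$ with connection gives the
Chern--Weil map of CDGAs
$$\Omega_W(S)\lra\Omega^*(P\times_WS;\C).$$
It is compatible with pullback and isomorphism of bundles with
connection, with equivariant maps of $S$, and with extension of the
structure group. By Cartan's theorem it is a cohomology isomorphism in
degrees $<k$ when $P$ is $k$-connected. See \cite[Section 7.6]{BGV} and
\cite{GuS}.

For a compact smooth $G$-manifold $X$, put
$\Omega_X(F)=\Omega_{W^e(F)}(X^{t(F)})$. A point $g\in\cF(F,E)$ gives a
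map $X^{t(F)}\lra X^{t(E)}$ equivariant along $c_g$, and hence a map
$\Omega_X(E)\lra\Omega_X(F)$. Since $W^e(E)$ acts trivially on
$\Omega_X(E)$, this depends only on the component of $g$. Thus $\Omega_X$
is a strict functor on $\cD^{\op}$. The isotropy of $X$ need not lie in
$\cV$, as only the diagram of $\cV$-fixed points is used in $\Omega_X$
and $C_X$.

\begin{prop}\label{prop:cartan}
There is an equivalence $\Omega_X\simeq C_X\otimes\C$ of
$\cD^{\op}$-diagrams of complex CDGAs, natural in $X$.
\end{prop}

\begin{proof}
Write $S_\bullet$ for the smooth singular complex of a manifold $S$. We
present $\cF$ by the simplicial category with morphisms
$\cF(F,E)_\bullet$. Define a simplicial set $Y(F)$ by
$$Y(F)_n=\Omega^1(\Delta^n;\fw(F))\times C^\infty(\Delta^n,X^{t(F)}).$$
A simplex $(\alpha,m)$ is a connection on the trivial $W^e(F)$-bundle
over $\Delta^n$, together with a section of the associated bundle. A
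smooth map $g:\Delta^n\lra\cF(F,E)$ can be written as $wg_0$, with $g_0$
constant and $w:\Delta^n\lra W^e(E)$. We put
$$g\cdot(\alpha,m)=
\big(\mathrm{Ad}_w\,(c_{g_0})_*\alpha-dw\,w^{-1},\ gm\big).$$
This is extension of the structure group along $c_{g_0}$, followed by the
gauge transformation $w$. It does not depend on the choice of $g_0$.
Since $g_0w'=c_{g_0}(w')g_0$ for $w'\in W(F)$, it makes $Y$ a simplicial
functor on $\cF$. The simplicial vector space $\Omega^1(\Delta^\bullet)$
is contractible, because forms on the boundary of a simplex extend over
it. Forgetting $\alpha$ is therefore an equivalence $Y\lra\tau^*X$.

Let $\overline{Y}(F)=Y(F)/W^e(F)_\bullet$ be the strict quotient. The map
of quotients induced by $g$ depends only on its component. So
$\overline{Y}$ is a functor on $\cD$, and $Y\lra q^*\overline{Y}$ is a
simplicial natural transformation. Its adjoint $q_!Y\lra\overline{Y}$ is,
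at each flag, the map from homotopy orbits to orbits.

For a simplicial set $Z$ let $A_{DR}(Z)$ be the CDGA of compatible smooth
complex forms on its simplices. The inclusion of the polynomial forms
with complex coefficients is a quasi-isomorphism
\cite[Section 11]{FHT}. Given $(\alpha,m)$, we apply the Chern--Weil map
of $\alpha$ and pull back along $m$, obtaining
$\Omega_X(F)\lra\Omega^*(\Delta^n;\C)$. The compatibilities listed above
show that this defines a strictly natural map
$\Omega_X\lra A_{DR}(\overline{Y})$. We obtain a map of diagrams
$$\kappa:\Omega_X\lra A_{DR}(\overline{Y})\lra A_{DR}(q_!Y)
\simeq C_X\otimes\C ,$$
natural in $X$. The last equivalence uses the fact that the Borel
constructions have finite dimensional homology in each degree.

It remains to check $\kappa$ at one flag. Write $W=W^e(F)$ and
$S=X^{t(F)}$. Choose a $k$-connected compact principal $W$-bundle $P$,
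with a connection $\omega$. The map
$$(P\times S)_\bullet\lra Y(F),\qquad (p,m)\longmapsto(p^*\omega,m)$$
is $k$-connected, and is equivariant for the action
$w(p,m)=(pw^{-1},wm)$ of $W_\bullet$. This action is free, with quotient
$(P\times_WS)_\bullet$. Passing to homotopy orbits gives a map
$H^*(C_X(F)\otimes\C)\lra H^*(P\times_WS;\C)$ which is an isomorphism in
degrees $<k$. By construction its composite with $\kappa$ is the
Chern--Weil map of $\omega$, which is also an isomorphism in these
degrees. Since $k$ is arbitrary, $\kappa$ is an equivalence.
\end{proof}

\subsection{Descent to the rationals}
In this subsection a diagram is a functor from a fixed small category to
unbounded CDGAs, and we use the projective model structure. A
\emph{formality} of $A$ is an isomorphism $A\cong H^*(A)$ in the homotopy
category of diagrams which induces the identity on cohomology. Given
$f:C\lra A$, formalities $\phi_C$ and $\phi_A$ are \emph{compatible} if
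$\phi_Af=H^*(f)\phi_C$ in the homotopy category.

An \emph{Euler derivation} of $A$ is a natural derivation $\theta$ of
degree 0 which commutes with $d$ and acts on $H^n(A)$ as multiplication
by $n$.

\begin{lemma}\label{lem:euler}
An Euler derivation determines a zigzag of quasi-isomorphisms
$A\lla A''\lra H^*(A)$ inducing the identity on cohomology. It is natural
in the pair $(A,\theta)$.
\end{lemma}

\begin{proof}
Adjoin variables $s,z$ of degree 0 and an exterior variable $\epsilon$ of
degree 1, and form the diagram of CDGAs
$$A'=A[s,z,z^{-1},\epsilon],\qquad
d'=d+\epsilon\,(\partial_s+z\partial_z-\theta).$$
It is the sum of the subcomplexes $A'_k$ spanned by the terms in which
$z$ has exponent $k$, and $A'_kA'_l\subseteq A'_{k+l}$. The complex
$A'_k$ is the homotopy fibre of $\partial_s+k-\theta$ on $A[s]$. On
$H^n(A)[s]$ this operator is $\partial_s+(k-n)$. It is bijective if
$n\neq k$, and it is surjective with kernel $H^k(A)$ if $n=k$. Thus the
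cohomology of $A'_k$ is $H^k(A)$, concentrated in degree $k$. The map
$A'\lra A$ given by $s,\epsilon\mapsto0$ and $z\mapsto1$ is therefore a
quasi-isomorphism.

Let $A''_k\subseteq A'_k$ consist of the elements of degree $<k$ and the
cocycles of degree $k$. Then $A''=\bigoplus_kA''_k$ is a subalgebra. Its
inclusion in $A'$ and its projection to
$\bigoplus_kH^k(A'_k)=H^*(A)$ are quasi-isomorphisms of algebras.
\end{proof}

\begin{prop}\label{prop:descent}
Let $C$ be a diagram over $\Q$ and let $\phi$ be a formality of
$C\otimes\C$. Then $C$ has a formality $\psi$ with the following
property. For every $f:C\lra A$, if $A\otimes\C$ has a formality
compatible with $\phi$, then $A$ has one compatible with $\psi$.
\end{prop}

\begin{proof}
Write $C_{\C}=C\otimes\C$. We may assume that $C$ is cofibrant, so that
$\phi$ is an actual map $C_{\C}\lra H^*(C_{\C})$. It is surjective, since
it induces the identity on cohomology. Let $\eta$ have degree 0 and
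square zero, and let $\nu$ be the derivation of $H^*(C_{\C})$ which
multiplies by the degree. The map of square zero extensions
$$C_{\C}\oplus\eta C_{\C}\lra C_{\C}\oplus\eta H^*(C_{\C})$$
induced by $\phi$ is a trivial fibration. We may therefore lift the
algebra map $a\mapsto a+\eta\,\nu\phi(a)$ through it. The lift has the
form $a\mapsto a+\eta\,\theta(a)$, where $\theta$ is a natural derivation
commuting with $d$ and $\phi\theta=\nu\phi$. So $\theta$ is an Euler
derivation of $C_{\C}$.

Fix a $\Q$-linear map $\lambda:\C\lra\Q$ with $\lambda(1)=1$. The map
$1\otimes\lambda:C_{\C}\lra C$ is a natural retraction of differential
graded $C$-modules. Hence $(1\otimes\lambda)\theta|_C$ is an Euler
derivation of $C$. Let $\psi$ be the formality it gives by Lemma
\ref{lem:euler}.

Now suppose $A_{\C}$ has a formality $\phi_A$ compatible with $\phi$. We
may assume that $f$ is a cofibration and, by homotopy extension, that
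$\phi_Af=H^*(f)\phi$ holds strictly. The lifting problem for $A_{\C}$
then has the solution $a\mapsto f(a)+\eta f\theta(a)$ on $C_{\C}$, and
this extends over the cofibration $f$. We obtain an Euler derivation
$\theta_A$ of $A_{\C}$ with $\theta_Af=f\theta$. After applying
$1\otimes\lambda$ the two rational derivations are still intertwined by
$f$. Naturality in Lemma \ref{lem:euler} completes the proof.
\end{proof}

\begin{cor}\label{cor:formal}
There is an equivalence $C_{\pt}\simeq R$ in $\Fun(\cD^{\op},\CAlg)$
inducing the identity on cohomology.
\end{cor}

\begin{proof}
The diagram $\Omega_{\pt}$ has zero differential, so Proposition
\ref{prop:cartan} gives a formality $\phi$ of $C_{\pt}\otimes\C$.
Represent $C_{\pt}$ by a strict diagram \cite[1.3.4.25]{HA} and apply
Proposition \ref{prop:descent}.
\end{proof}

We fix the formality $\psi$ obtained in this way, and use it from now on
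to regard $C_X$ as a diagram under $R$. We do not claim that it is
independent of the choices.

\section{Models}
\label{sec:models}
We know that $H^*(C_X)$ is extended. It remains to arrange this before
passing to cohomology, and then to put the pieces together.

\subsection{Strictly extended algebras}
\begin{lemma}\label{lem:strict}
There are functors $I$ and $J$ from $R$-algebras to $R$-algebras, and
natural maps
$$IA\lra JA\lla A,$$
with the following properties.

(a) $IA$ is extended.

(b) $A\lra JA$ is a quasi-isomorphism.

(c) $IA\lra JA$ is a quasi-isomorphism if $H^*(A)$ is extended, and an
isomorphism if $A$ is extended.
\end{lemma}

\begin{proof}
Let $E$ be a flag with top $K$. Let $\sigma$ run through the sequences
$H_0\supseteq\cdots\supseteq H_n$ in $\cV$ with $H_n\supseteq K$,
repetitions being allowed. We also write $\sigma$ for the underlying
flag. Put
$$I^n(E)=\Big[\prod_\sigma
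R(\sigma\cup E)\otimes_{R(\sigma)}A(\sigma)\Big]^{N^e(E)},\qquad
J^n(E)=\Big[\prod_\sigma A(\sigma\cup E)\Big]^{N^e(E)}.$$
The abstract group $N^e(E)$ acts by the conjugation maps, permuting the
factors. Its subgroup $b(E)$ acts trivially, so the action factors
through $W^e(E)$.

If $E\subseteq F$ then $t(F)\supseteq K$ and $N^e(F)\subseteq N^e(E)$. We
obtain maps $I^n(E)\lra I^n(F)$ and $J^n(E)\lra J^n(F)$ by projecting to
the factors with $H_n\supseteq t(F)$ and applying the structure maps.
Together with conjugation, these make $I^n$ and $J^n$ into $R$-algebras.
They are cosimplicial in $n$: for $\alpha:[m]\lra[n]$, the
$\sigma$-component of $\alpha_*a$ is the image of $a_{\alpha^*\sigma}$.
The structure maps of $A$ give cosimplicial maps
$I^\bullet\lra J^\bullet\lla A$, with $A$ constant.

Define $IA$ and $JA$ by applying the Thom--Whitney totalization
$$\Tot(T^\bullet)=\int_{[n]}A_{PL}(\Delta^n)\otimes T^n$$
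at each flag. This takes cosimplicial CDGAs to CDGAs, and it is naturally
quasi-isomorphic to the usual total complex \cite{Navarro}.

(a) Put $V_\sigma=R(\sigma\cup K)\otimes_{R(\sigma)}A(\sigma)$. By Lemma
\ref{lem:segal}, the factor of index $\sigma$ in $I^n(E)$ is
$R(E)\otimes_{R(K)}V_\sigma$. The group $W^e(E)$ acts trivially on
$R(E)$. It acts on $\prod_\sigma V_\sigma$ through the map
$W^e(E)\lra W^e(K)$, which is surjective by Lemma \ref{lem:open}(b).
Products and invariants are limits, so Corollary \ref{cor:limits} gives
$$I^n(E)=R(E)\otimes_{R(K)}\Big[\prod_\sigma V_\sigma\Big]^{W^e(K)}
=R(E)\otimes_{R(K)}I^n(K).$$
Thus $I^n$ is extended. So is $IA$, since it is a limit of the extended
modules $A_{PL}(\Delta^m)\otimes I^n$.

(b) Since $K$ belongs to $E$, appending $K$ to $\sigma$ does not change
$\sigma\cup E$, and this operation commutes with $N^e(E)$. The formula
$(ha)_\sigma=a_{(\sigma,K)}$ therefore defines an extra codegeneracy for
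the augmented cosimplicial complex $A(E)\lra J^\bullet(E)$.

(c) The flags $\sigma$ and $\sigma\cup E$ have the same top, and
$R(\sigma\cup E)$ is free over $R(\sigma)$ by Lemma \ref{lem:segal}.
Hence
$$R(\sigma\cup E)\otimes_{R(\sigma)}A(\sigma)\lra A(\sigma\cup E)$$
is a quasi-isomorphism if $H^*(A)$ is extended, and an isomorphism if $A$
is. The invariants of the whole product form the product, over
representatives $\sigma$ of the orbits, of the invariants of the
stabilizers. The stabilizer of $\sigma$ acts through the finite group
$W^d(\sigma\cup E)$, so taking its invariants is exact. The assertion
follows for each $I^n\lra J^n$, and then for the totalizations.
\end{proof}

Call a diagram split if all its values are split.

\begin{prop}\label{prop:strict}
After inverting quasi-isomorphisms, the category of split CDGAs in $\cU$
becomes equivalent to the full subcategory of
$\Fun(\cD^{\op},\CAlg)_{R/}$ consisting of split diagrams with cohomology
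in $\cU$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sullivan}(a) we may replace $\CAlg$ by the
$\infty$-category of non-negatively graded CDGAs. Diagrams in this are
presented by strict diagrams with the projective model structure
\cite[1.3.4.25]{HA}. Each $R(F)$ is a cofibrant CDGA, so the pushout of a
cofibration $R'\lra A$ along a cofibrant replacement $R'\lra R$ is a
homotopy pushout at each flag. Hence the model category of $R$-algebras
presents the $\infty$-category of diagrams under $R$.

In a model category with functorial factorizations, a full subcategory
closed under weak equivalences localizes to a full subcategory, since
mapping spaces in both are calculated by the same zigzags of length three
\cite{DKfun}. So the $\infty$-category in the statement is the
localization of the category of split $R$-algebras with extended
cohomology.

Consider the inclusion of the extended algebras in this category. By
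Lemma \ref{lem:strict}, $I$ is a functor in the other direction, and it
preserves quasi-isomorphisms. The natural zigzag $IA\lra JA\lla A$ joins
each composite to the identity, because it consists of extended algebras
when $A$ is extended. The two localizations are therefore equivalent.
\end{proof}

\subsection{The model for $G$-spaces}
Suppose $X^H$ has finitely many components for each $H\in\cV$. Then $C_X$
is split, and its cohomology is extended by Proposition \ref{prop:borel}.
We write $A_X$ for the CDGA in $\cU$ which corresponds to it under
Proposition \ref{prop:strict}.

\begin{thm}\label{thm:main}
Let $G$ be any compact Lie group and $\cV$ any set of subgroups closed
under conjugation. The functor $X\longmapsto A_X$ is a contravariant
equivalence between

(i) the $\infty$-category of admissible rational $G$-spaces with isotropy
in $\cV$, and

(ii) the $\infty$-category obtained from admissible CDGAs in
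$\cU(G|\cV)$ by inverting quasi-isomorphisms.

\noindent For every flag $F$ and every $H\in\cV$ we have
$$H^*(A_X(F))\cong H^*_{W^e(F)}(X^{t(F)}),\qquad
\Q\otimes^{\mathbb{L}}_{R(H)}A_X(H)\simeq C^*(X^H).$$
\end{thm}

\begin{proof}
By Proposition \ref{prop:subdiv}, (i) is equivalent to the
$\infty$-category of local functors from $\cF$ to admissible rational
spaces. By Lemma \ref{lem:sullivan}(b), its opposite is equivalent to
that of local functors from $\cF^{\op}$ to admissible CDGAs. By
Proposition \ref{prop:borel} and Corollary \ref{cor:formal}, these
correspond to the diagrams $A$ under $R$ for which $H^*(A)$ lies in $\cU$
and each $\Q\otimes^{\mathbb{L}}_{R(H)}A(H)$ is admissible.

Such a diagram is split. Indeed the Koszul complex has exterior
generators of positive degree, so that $H^0(A(F))=H^0(A(H))$ agrees with
$H^0(\Q\otimes^{\mathbb{L}}_{R(H)}A(H))$, where $H=t(F)$. Proposition
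\ref{prop:strict} now identifies these diagrams with (ii). The first
formula is the definition of $C_X$, and the second is the description of
the inverse in Proposition \ref{prop:borel}.
\end{proof}

If $X$ is admissible but not rational then $A_X\simeq A_{X_{\Q}}$. Thus
two admissible $G$-spaces have the same rationalization if and only if
their models are quasi-isomorphic. When there are finitely many orbit
types, as for a compact $G$-manifold, we may take $\cV/G$ finite. The
model is then a finite diagram of algebras over polynomial rings.

\section{K\"ahler manifolds}
\label{sec:kahler}
Proposition \ref{prop:cartan} gives access to the model of a manifold
through differential forms. In the K\"ahler case this lets us write the
model down.

\subsection{The Cartan double complex}
Suppose a compact connected group $W$ acts on a compact K\"ahler manifold
$S$, preserving the K\"ahler structure. Give $\fw^*$ bidegree $(1,1)$.
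Then $d_W=\partial_W+\overline{\partial}_W$, where
$$\partial_W=\partial-\textstyle\sum_au_a\,\iota(\xi_a^{0,1}),\qquad
\overline{\partial}_W=\overline{\partial}-\sum_au_a\,\iota(\xi_a^{1,0})$$
are derivations of bidegrees $(1,0)$ and $(0,1)$. Since $d_W^2=0$, they
make $\Omega_W(S)$ a double complex. The next lemma is known
\cite{Lillywhite,Teleman}, and we include a short proof of the form we
need.

\begin{lemma}\label{lem:ddbar}
If the action is Hamiltonian, then $\overline{\partial}_W$ induces zero
on $H^*(\Omega_W(S),\partial_W)$, and the natural maps of CDGAs
$$(\Omega_W(S),d_W)\lla(\ker\partial_W,\overline{\partial}_W)\lra
\big(H^*(\Omega_W(S),\partial_W),0\big)$$
are quasi-isomorphisms.
\end{lemma}

\begin{proof}
A double complex is a bigraded module over the exterior algebra on its
two differentials. Call it \emph{good} if it is the sum of a free module
and a module with zero differentials. The assertions are immediate for
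good double complexes. Filter $\Omega_W(S)$ by polynomial degree, and let
$Q_p$ be the quotient by the terms of polynomial degree $>p$. Since $Q_p$
agrees with $\Omega_W(S)$ in total degrees $\leq2p$, it is enough to show
that every $Q_p$ is good.

By Hodge theory, $\Omega^*(S;\C)$ is the sum of the harmonic forms and
the free module on the image of $\partial^*\overline{\partial}{}^*$. This
decomposition is $W$-invariant. Hence the subquotient
$T_p=(\Sym^p(\fw^*)\otimes\Omega^*(S;\C))^W$ is good, with total
cohomology $\Sym^p(\fw^*)^W\otimes H^*(S;\C)$. For a Hamiltonian action
on a compact manifold, $H^*_W(S)\cong H^*(BW)\otimes H^*(S)$ additively
\cite[5.8]{Kirwan}. So the spectral sequence of the filtration collapses,
as does that of each $Q_p$. In particular
$$\dim H^*(Q_p)=\dim H^*(T_p)+\dim H^*(Q_{p-1}).$$

Assume that $Q_{p-1}$ is good, and consider
$0\lra T_p\lra Q_p\lra Q_{p-1}\lra0$. Free modules over the exterior
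algebra are both projective and injective, so the free summands of $T_p$
and $Q_{p-1}$ split off from $Q_p$. What remains has dimension
$\dim H^*(T_p)+\dim H^*(Q_{p-1})$. This is also the dimension of its
total cohomology, so its differentials vanish.
\end{proof}

\subsection{Formality of the model}
\begin{thm}\label{thm:kahler}
Let a compact Lie group $G$ act on a compact K\"ahler manifold $X$,
preserving the K\"ahler structure, and suppose that the action of the
identity component is Hamiltonian. Then $A_X$ is quasi-isomorphic, as a
CDGA in $\cU(G)$, to the algebra
$$H_X: F\longmapsto H^*_{W^e(F)}(X^{t(F)};\Q)$$
with zero differential.
\end{thm}

\begin{proof}
Each $X^{t(F)}$ is a compact K\"ahler submanifold. The Lie algebra
$\fw(F)$ lifts to an ideal in the Lie algebra of $N(F)$, so restricting
the moment map shows that $W^e(F)$ acts on it in a Hamiltonian fashion.
The structure maps of $\Omega_X$ preserve bidegrees, so the zigzag of
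Lemma \ref{lem:ddbar} is a zigzag of $\cD^{\op}$-diagrams under
$\Omega_{\pt}$. By Proposition \ref{prop:cartan}, $C_X\otimes\C$ has a
formality compatible with $\phi$. By Proposition \ref{prop:descent},
$C_X$ has a formality compatible with $\psi$. Thus $C_X\simeq H_X$ under
$R$, and we apply Proposition \ref{prop:strict}.
\end{proof}

Any holomorphic action of $G$ preserves a K\"ahler metric, by averaging.
The Hamiltonian condition is automatic if $H^1(X)=0$, and it holds for
linear actions on smooth projective varieties. Combining Theorems
\ref{thm:main} and \ref{thm:kahler} gives the following.

\begin{cor}
Let $X$ and $Y$ be as in Theorem \ref{thm:kahler}, and suppose that the
components of their fixed point sets are nilpotent. Every map of algebras
$H_Y\lra H_X$ in $\cU(G)$ is induced by a $G$-map $X_{\Q}\lra Y_{\Q}$.
In particular, $X_{\Q}$ and $Y_{\Q}$ are $G$-homotopy equivalent if and
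only if $H_X\cong H_Y$.\qed
\end{cor}

\section{Finite complexes}
\label{sec:finite}
Every admissible algebra is realized by a $G$-space, but the Localization
Theorem and the Lefschetz theorem show that it need not be realized by a
finite one. In this section we find all the obstructions in the simply
connected case. We assume throughout that $\cV/G$ is finite.

\subsection{The obstruction}
Let $A$ be a $\cD^{\op}$-diagram of CDGAs and let $K\in\cV$. Define
$P_K(A)$ to be the total complex of the finite sequence
$$A(K)\lra\Big[\prod_{H_0\supset K}A(H_0,K)\Big]^{W^e(K)}\lra
\Big[\prod_{H_0\supset H_1\supset K}A(H_0,H_1,K)\Big]^{W^e(K)}
\lra\cdots .$$
The maps are the alternating sums of the structure maps corresponding to
omission of one $H_i$. As in the proof of Lemma \ref{lem:strict}(c), each
term is an exact functor of $A$, so $P_K$ preserves quasi-isomorphisms.
The cohomology $H^*(P_KA)$ is a module over $H^0(A(K))$, with a
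compatible action of $W^d(K)$. The next lemma shows that it counts cells
of type $G/K$.

\begin{lemma}\label{lem:cells}
Let $L\in\cV$. If $L$ is not conjugate to $K$ then $P_K(C_{G/L})$ is
acyclic. The cohomology of $P_K(C_{G/K})$ is the ring of functions on
$W^d(K)$, in degree 0.
\end{lemma}

\begin{proof}
For $G/K$ only the first term has any cohomology, and this is
$H^*_{W^e(K)}(W(K))$. Now suppose that $L$ is not conjugate to $K$. It
suffices to show that the sequence obtained by taking the cohomology of
each term is exact.

Let $F$ have bottom $K$. For $x\in(G/L)^{t(F)}$, let $R_x(F)$ be the
cohomology of the classifying space of the identity component of
$(N(F)\cap G_x)/K$. The orbits of $W^e(F)$ on $(G/L)^{t(F)}$ are open by
Lemma \ref{lem:open}(a), so restriction to points gives
$$H^*_{W^e(F)}\big((G/L)^{t(F)}\big)=\Big[\prod_xR_x(F)\Big]^{W^e(F)}.$$
The sequence in question therefore has terms
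$\big[\prod_x\prod_FR_x(F)\big]^{W^e(K)}$. Here $x$ runs through
$(G/L)^K$, and $F$ runs through the flags of subgroups of $G_x$ of a
given length with bottom $K$.

By hypothesis $G_x\supset K$, and clearly $R_x(G_x\cup F)=R_x(F)$. Put
$(ha)_{x,F}=a_{x,G_x\cup F}$ if $G_x\notin F$, and $(ha)_{x,F}=0$
otherwise. This is the usual contraction of a cone, and it commutes with
$W^e(K)$.
\end{proof}

\subsection{Realization}
A primitive idempotent $e\in H^0(A_X(K))$ corresponds to a component of
$X^K$. We write $\Gamma_e$ for its stabilizer in $W^d(K)$. With Lemma
\ref{lem:cells} in hand, the proof of the next theorem follows Wall's
method \cite{Wall}, one orbit type at a time as in \cite{Luck}.

\begin{thm}\label{thm:finite}
Let $X$ be an admissible rational $G$-space such that the components of
$X^H$ are simply connected for all $H\in\cV$. Then $X$ is the
rationalization of a finite $G$-CW complex with isotropy in $\cV$ if and
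only if, for every $K\in\cV$ and every primitive idempotent
$e\in H^0(A_X(K))$,

(i) $eH^*(P_KA_X)$ is finite dimensional, and

(ii) its Euler characteristic, as a virtual representation of
$\Gamma_e$, is an integer multiple of the regular representation.
\end{thm}

\begin{proof}
On $G$-spaces $Y$ over $X$, the functor $eH^*(P_KC_Y)$ takes values in
$\Q\Gamma_e$-modules and has Mayer--Vietoris sequences. By Lemma
\ref{lem:cells} its value on an orbit is finitely generated and free.
Induction on cells shows that the conditions are necessary.

For the converse, let $\cV'\subseteq\cV$ be closed under conjugation and
under passage to larger members of $\cV$. Suppose we have a finite
complex $Y$ with isotropy in $\cV'$, and a map $Y\lra X$, such that for
$H\in\cV'$ the components of $Y^H$ are simply connected and
$Y^H\lra X^H$ is a rational equivalence. We begin with $\cV'$ and $Y$
empty. Let $K$ be maximal in $\cV\setminus\cV'$. We extend the hypothesis
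to $K$ by attaching finitely many cells of type $G/K$, which does not
change $Y^H$ for $H\in\cV'$.

By Lemma \ref{lem:cells}, $P_KC_Y$ is acyclic. The map
$P_KC_X\lra P_KC_Y$ is a quasi-isomorphism on every term except the
first. Hence
$$H^*(P_KA_X)\cong H^*_{W^e(K)}(X^K,Y^K).$$
We treat the $W(K)$-orbits of components of $X^K$ separately. Let $X'$ be
a component, with idempotent $e$ and stabilizer $W'\subseteq W(K)$, and
let $Y'$ be its inverse image in $Y^K$. Write $h_*$ for the
$W^e(K)$-equivariant Borel homology of $(X',Y')$. By duality it
satisfies (i) and (ii). Attaching a cell $G/K\times D^n$ to $Y$ over $X'$
attaches $W'\times D^n$ to $Y'$. The relative Borel homology of this cell
is $\Q\Gamma_e$ in degree $n$, so (i) and (ii) continue to hold, and
$h_i$ changes only for $i=n,n+1$.

The space $Y'$ has the homotopy type of a finite complex. Finitely many
cells of dimension $\leq2$ therefore make it non-empty, connected and
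simply connected. Suppose now that $n\geq 2$ and $h_i=0$ for $i<n$. By
the Serre spectral sequence and the rational Hurewicz theorem,
$$h_n\cong H_n(X',Y';\Q)\cong\pi_n(X',Y')\otimes\Q .$$
So we can kill $h_n$ with finitely many $n$-cells. By (i), after finitely
many such steps $h_*$ is concentrated in a single degree. By (ii) it is
then a free $\Q\Gamma_e$-module, and attaching cells along a basis makes
$h_*=0$. The Serre spectral sequence shows that $Y'\lra X'$ is now a
rational equivalence. This completes the inductive step.
\end{proof}

\subsection{Spheres with an action of $SU(3)$}
We return to the example of Subsection \ref{subsec:small}. Take exterior
generators $u,v,w$ of odd degrees $\geq3$, and put
$$A(G)=\Lambda(u),\qquad A(H)=\Q[x]\otimes\Lambda(v),\qquad
A(1)=\Q[c_2,c_3]\otimes\Lambda(w),$$
with zero differentials. Define the structure maps by
$$v\mapsto\alpha u,\qquad w\mapsto\beta v,\qquad w\mapsto\gamma u,$$
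where $\alpha\in\Q[x]$, $\beta\in\Q[x,y]$ and $\gamma\in\Q[c_2,c_3]$ are
homogeneous of the appropriate degrees. Condition (\ref{eq:assoc}) reads
$$\gamma(y-x^2,-xy)=\alpha(x)\,\beta(x,y).$$
By Theorem \ref{thm:main}, each solution is the model of an
$SU(3)$-space $X$ for which $X^G$, $X^H$ and $X$ are rational spheres.

All the Weyl groups are connected, so only Condition (i) of Theorem
\ref{thm:finite} matters. It holds at $G$. At $H$ it says that
$\alpha\neq0$, so that $\alpha$ is a scalar multiple of some $x^k$. At
the trivial group it then says that $\gamma\neq0$ and that
$$\Q[c_2,c_3]/(\gamma)\lra\Q[x,y]/(x^k)$$
has finite dimensional kernel and cokernel. If we filter by powers of
$c_3$ and of $x$, the map $\Q[c_2,c_3]\lra\Q[x,y]$ becomes multiplication
by $(-y)^j$ on the $j$th subquotient $\Q[y]$. Hence $c_3^k$ divides
$\gamma$, the kernel is $(c_3^k)/(\gamma)$, and the cokernel has
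dimension $k(k-1)/2$.

Thus $X$ is the rationalization of a finite complex with isotropy in
$\cV$ exactly when $\alpha$, $\beta$ and $\gamma$ are non-zero scalar
multiples of $x^k$, $y^k$ and $c_3^k$. Up to scalars these are the Euler
classes which occur for the unit sphere in
$(\C^3)^k\oplus\R^{|u|+1}$.

\end{document}
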